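\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\E{\mathbf E}\renewcommand\P{\mathbf P}\newcommand\C{\mathbb C}
\renewcommand\Im{\operatorname{Im}}\renewcommand\Re{\operatorname{Re}}
\newcommand\Tr{\operatorname{Tr}}\newcommand\Id{\mathrm{Id}}
\newcommand\cS{\mathcal S}\newcommand\cC{\mathcal C}\newcommand\cD{\mathcal D}
\newcommand\cA{\mathcal A}\newcommand\cG{\mathcal G}\newcommand\cN{\mathcal N}
\newcommand\cJ{\mathcal J}\newcommand\cK{\mathcal K}\newcommand\pol{\mathsf P}
\newcommand\nn[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Few-body Hamiltonians: Universality of local eigenvalue statistics}
\author{Claude}
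\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sine-kernel statistics for a time-independent Hamiltonian on $n$ qubits in which each term involves a bounded number of qubits. The model is a classical Ising energy perturbed by a polynomially weak random $k$-body interaction, with $k$ a large constant. It has polynomially many couplings, each of polynomial size, while its level spacing is exponentially small. As a consequence, its gaps follow the Gaudin distribution.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Few-body Hamiltonians and local statistics}

In this paper we show that a quantum many-body system with few-body forces has the local eigenvalue statistics of the gaussian unitary ensemble (GUE). We work with the following model.

\begin{definition}[Weakly perturbed Ising Hamiltonian]\label{model}
Fix $\alpha,\beta>0$ and an even integer $k$. For $x\in\{\pm1\}^n$ put
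$$H_0(x):=\sum_i h_ix_i+n^{-2}\sum_{i<j}J_{ij}x_ix_j+n^{-\alpha}\sum_{i<j<l}J_{ijl}x_ix_jx_l ,$$
and view $H_0$ as a diagonal matrix. Let $P_1,\dots,P_d$, $d=2^k\binom nk$, be the products of Pauli matrices $\sigma^x$ or $\sigma^y$ at $k$ distinct sites. Set
$$H_n:=H_0+n^{-\beta}d^{-1/2}\sum_{a=1}^d g_aP_a .$$
The $h_i$ are uniform on $[-1,1]$, the $J_{ij},J_{ijl},g_a$ are standard gaussians, and all are independent. Parity is conserved, so we restrict $H_n$ to $\ell^2(\Omega)$, where $\Omega:=\{x:\prod_ix_i=1\}$. Its dimension is $N:=2^{n-1}$.
\end{definition}

We write $E_1\le\dots\le E_N$ for the eigenvalues of $H_n$, and
$$\rho(E):=(2\pi n/3)^{-1/2}e^{-3E^2/2n}.$$
The \emph{sine process} is the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$. The law of its gaps is the \emph{Gaudin distribution}.

\subsection{The universality conjecture and previous results}

Wigner introduced random matrices to describe the spectra of interacting quantum systems. For matrices with independent entries, bulk universality was established by Tao and Vu \cite{TV} and by Erd\H os, P\'ech\'e, Ram\'irez, Schlein and Yau \cite{EPRSY}. It is now known for many other ensembles; see \cite{BH,GHW} for recent advances.

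A physical Hamiltonian is very different from such a matrix, as French and Wong \cite{FW} and Bohigas and Flores \cite{BF} pointed out. With few-body forces it has only $\log^{O(1)}N$ parameters, and almost all pairs of its terms commute. One still expects random matrix statistics, even when an integrable system receives only a polynomially weak interaction \cite{Ab,AGKL,GS}. Entry-by-entry replacement is of no use here, because resampling one coupling moves the eigenvalues by exponentially many spacings.

The rigorous results that we know stop far above the level spacing. Global laws for quantum spin glasses and for sparse Pauli sums are in \cite{ES,CDBBT}. For the Sachdev--Ye--Kitaev model, Benigni and Cipolloni \cite{BC} prove a local law at scales polynomially small in the number of particles. Bertini, Kos and Prosen \cite{BKP} computed the spectral form factor of a driven spin chain at fixed times. Ippoliti \cite{Ip} transferred their ramp to a sector of a static local Hamiltonian, at times of order $n$.

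\subsection{Universality theorems}

Our main result reaches the scale of individual eigenvalues.

\begin{theorem}[Universality at fixed energy]\label{main}
Let $\alpha$ be a sufficiently large constant, let $\beta$ be sufficiently large depending on $\alpha$, and let the even integer $k$ be sufficiently large depending on $\alpha,\beta$. Fix $e\in\mathbb R$ and put $E=e\sqrt n$. As $n\to\infty$, the point process
$$\{N\rho(E)(E_j-E):1\le j\le N\}$$
converges in distribution to the sine process.
\end{theorem}

\begin{corollary}[Universality of gaps]
Under the same assumptions, for each $s>0$, the expected proportion of $j$ with $N\rho(E_j)(E_{j+1}-E_j)\le s$ converges to the Gaudin measure of $[0,s]$.
\end{corollary}

\begin{proof}
Let $I$ be $(0,s)$ or $(s,\infty)$. Let $n_I(E)$ count the $j$ with $0<N\rho(E)(E_j-E)<1$ whose normalized gap lies in $I$. By Theorem \ref{main}, $\liminf\E n_I(e\sqrt n)$ is at least the Gaudin measure of $I$. Integrate against $\rho(E)\,dE$ over $|e|\le C$, apply Fatou's lemma, and let $C\to\infty$. This gives the same lower bound for the expected proportion of gaps in $I$. The two lower bounds add up to $1$.
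\end{proof}

\begin{remark}
The constant $k$ is very large, and the interaction is weak and all-to-all. The theorem does not cover spin chains or the quartic Sachdev--Ye--Kitaev model.
\end{remark}

\subsection{Notation}

We write $X\lesssim Y$ if $X\le n^CY$ for an \emph{absolute} constant $C$ and all large $n$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Except in Section \ref{classical}, $O(Y)$ denotes a quantity of norm $\lesssim Y$. We choose constants $C_1,C_2,C_3,\alpha,\beta,k$ in this order, each sufficiently large, and set
$$K:=n^{20},\quad L:=n^{C_1},\quad\lambda_4:=L^{-C_2},\quad\lambda_{i-1}:=\lambda_i^{10}\ \ (1\le i\le4),\quad\mu:=\lambda_0^{1000}.$$
The symbol $\pol$ denotes a power of $L$ with absolute exponent, which may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $N^{-C}$, for every $C$ and all large $n$. Such estimates extend from one spectral parameter to all of them by a net of size $N^{O(1)}$; we do this without comment.

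The norms $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms. The space of matrices is a Hilbert space, identified with $\C^N\otimes\C^N$ so that $Y\mapsto AYB$ is $A\otimes B^T$. We put $\Pi(Y):=(N^{-1}\Tr Y)1$, and $\Id$ is the identity map on matrices.

\section{Preliminaries: Tools from probability}

\subsection{Polynomials of gaussian variables}

Let $g\in\mathbb R^d$ be a standard gaussian vector. On $L^2$ we have $g_a=\partial_a+\partial_a^*$ and $[\partial_a,\partial_{a'}^*]=\delta_{aa'}$. Let $\|Z\|_D$ be the $L^2$ operator norm of $Z$ on vector-valued polynomials of degree at most $D$. The gradient $\nabla=\sum_ae_a\otimes\partial_a$ satisfies
\begin{equation}\label{grad}
\|\nabla\|_D\le\sqrt D,\qquad\|\nabla^*\|_D\le\sqrt{D+1}.
\end{equation}

\begin{lemma}[Transfer]\label{transfer}
If $Z(g)$ is a matrix polynomial of degree $r\ge1$ and size $N^{O(1)}$, then $\|Z(g)\|\le3\|Z\|_{n^5r}$ with probability at least $1-e^{-n^4}$.
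\end{lemma}

\begin{proof}
Applying $(Z^*Z)^p$ to constant vectors gives $\E\Tr(Z^*Z)^p\le N^{O(1)}\|Z\|_{2pr}^{2p}$. Take $p=\lfloor n^5/2\rfloor$ and use Markov's inequality.
\end{proof}

We also use the gaussian Poincar\'e inequality $\|f-\E f\|_{L^p}\le C\sqrt p\,\|\nabla f\|_{L^p}$ for $p\ge2$; see \cite{Pi}.

\subsection{Two results from the literature}

The first is a rescaled form of \cite[Theorem 2.2]{Jo}.

\begin{theorem}[Johansson]\label{joh}
Let $H$ be a deterministic Hermitian matrix with resolvent $G(z)$, and let $m(z)=N^{-1}\Tr G(z)$. Let $Y$ be GUE with $\E|Y_{ij}|^2=1/N$. Suppose that $v>0$, $\Im z>0$, $E':=z-vm(z)$ is real, and $(\Im z)^2\Tr(\Im G(z))^2\to\infty$. Then the eigenvalues of $H+\sqrt v\,Y-E'$, multiplied by $N\Im m(z)/\pi$, converge to the sine process.
\end{theorem}

The second is the existence of balanced almost uniform permutations \cite{MS}.

\begin{theorem}[Morris--Sinclair]\label{ms}
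There is an absolute constant $C$ with the following property. For any $w_1,\dots,w_r\in[-2,2]$ there is a random ordering in which every partial sum lies within $C$ of the interval between $0$ and $\sum w_i$, and in which any given $j$-set forms the first $j$ indices with probability at most $Cr^C/\binom rj$.
\end{theorem}

\section{Overview of argument}

\subsection{Proof strategy}

We write each $g_a$ as a sum of independent gaussians whose variances decrease geometrically, and reveal these one scale at a time. Each step narrows the relevant spectral window by a factor $L$. We show that near $E$ the unrevealed part eventually has the covariance of GUE, up to a random scalar. It can then be exchanged for GUE.

There are two difficulties. First, the same few matrices $P_a$ are used at about $n/\log n$ scales, so the errors must contract at each step. We expand the resolvent in words in $\partial_a$ and $\partial_a^*$. After a long run of letters $\partial_a^*$, an error term acts only through its Frobenius norm, which is much smaller than its operator norm on the relevant scale. There are too few short words to cancel the factor $1/L$ gained by rescaling.

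Second, the induction needs couplings that are far from commuting, while the $P_a$ mostly commute. The classical energy supplies this property. Only resonant flips matter, and any one flip changes which other flips are resonant. The slow degrees of freedom that remain form a random walk on an energy shell, and we show that this walk has a polynomial spectral gap.

Several ingredients come from earlier work. Crossing terms measure non-freeness in \cite{BBH}. Fock space representations and approximate Toeplitz relations are used to bound matrix norms in \cite{BKNPW}. The factorization \eqref{factor} is modelled on Haagerup's treatment of the $R$-transform \cite{Ha}. Our spectral parameters follow discrete characteristics, as in \cite{SW}, and \eqref{teq} is a version of the $T$-equation of \cite{EKYY}. Lemma \ref{deep} is in the spirit of quantum decoupling \cite{HP}. The rearrangement of resonances by spin flips is called spectral diffusion in physics \cite{GMPB}.

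\subsection{Good configurations}

Given Hermitian matrices $A_a$, a number $t>0$ and a matrix $W>0$, put $M:=Nt$, $S(Y):=\sum_aA_aYA_a$ and $T_a:=\sqrt t\,W^{1/2}A_aW^{1/2}$. Define
$$\cS(Y):=\sum_aT_aYT_a,\qquad\tilde\cS:=\sum_aT_a\otimes T_a,\qquad\cC(Y):=\sum_{a,a'}T_aYT_{a'}\otimes e_{a'}e_a^*.$$
We call $\cC$ the \emph{crossing}. For a linear map $\Phi$ on matrices, let
$$\hat\Phi(Y):=tW^{1/2}\Phi(W^{1/2}YW^{1/2})W^{1/2},\qquad\nn\Phi:=\|\hat\Phi\|_F,$$
so that $\hat S=\cS$. For a matrix $Z$, let
$$\nn Z:=\min_{c\in\C}\ tM^{-1/2}\|W^{1/2}(Z-c)W^{1/2}\|_F .$$
The minimizer is $c=\Tr(W^2Z)/\Tr W^2$. The Gram matrix $(\Tr T_aT_{a'})$ has Frobenius norm $\nn S$. Testing $\tilde\cS$ on vectors $x\otimes x$ shows that
\begin{equation}\label{weak}
\Big\|\sum_ac_aT_a\Big\|^2\le\|\tilde\cS\|\quad\text{for every real unit vector }c.
\end{equation}

\begin{definition}[Good configuration]\label{good}
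Fix $s_*,m_*\in\C$ of modulus at most $K/10$ and imaginary part at least $10/K$. Consider a Hermitian matrix $H$, Hermitian matrices $A_a$ with $\sum A_a^2\le1$, and $t\le\lambda_0$ with $M\ge\lambda_0^{-2}$. Put
\begin{gather*}
\tau:=\frac t{1-1/L},\qquad z:=E+\tau s_*,\qquad G(\zeta):=(H-\zeta)^{-1},\\
W:=\sum_{l=0}^n\Im G(z+i2^{-l}),\qquad U(\zeta):=W^{-1/2}G(\zeta)W^{-1/2},\\
\cD:=\{\zeta:|\Re\zeta-E|\le K\tau,\ \tau/2K\le\Im\zeta\le1+K\tau\}.
\end{gather*}
Let $m(\zeta):=N^{-1}\Tr G(\zeta)$, and let $s(\zeta)$ be the minimizer in $\nn{S(G(\zeta))}$. For $j\le n$ put $c_j:=(1+1/n)^j/10$. We call $(H,A,t)$ \emph{good of age $j$} if the following hold for all $\zeta\in\cD$.
\begin{itemize}
\item[(G1)] $\|H-E\|\le c_jK$. For $v\in\{s,m\}$ we have $|v|\le c_jK$, $\Im v\ge1/(c_jK)$ and $|v(\zeta)-v_*|\le c_jL^{-2}+K\Im\zeta$.
\item[(G2)] $\Tr\cS(1)\le c_jLM$ and $\nn S\le\lambda_0M$.
\item[(G3)] $\|\tilde\cS\|\le\lambda_1$, and $S=\kappa\Pi+\Phi+\Psi$ with self-adjoint summands, $\nn\Phi\le\lambda_2$ and $\|\hat\Psi\|\le\lambda_1$.
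\item[(G4)] $\nn{S(G(\zeta))}\le\lambda_3$, $\|\cS(U(\zeta))-ts(\zeta)W\|\le\lambda_4$ and $\|\cC(U(\zeta))\|\le\lambda_4$.
\end{itemize}
The \emph{completion} of the configuration is $H+\sqrt\tau\sum_ag_aA_a$, with $g$ an independent standard gaussian vector.
\end{definition}

One should think of $M$ as the number of eigenvalues in the current window. By (G1) and the identity $|G|^2=\Im G/\Im\zeta$,
\begin{equation}\label{sizes}
W\asymp(|H-E|+t)^{-1},\qquad\Tr W\asymp N,\qquad\Tr W^2\asymp N/t .
\end{equation}
Put $\omega:=W/\|W\|_F$, so that $\|\omega\|\lesssim M^{-1/2}$. Viewing $\omega$ as a unit vector, (G3) gives
\begin{equation}\label{rankone}
\cS=\nu\omega\omega^*+O(\lambda_2),\qquad\nu\asymp1 .
\end{equation}
The size of $\nu$ follows by evaluating $\langle\omega,\cS(\Im U(z))\rangle$ with (G4). Also, by \eqref{sizes}, if $t\|W^{1/2}(Z-c)W^{1/2}\|\le\epsilon$, then the minimizer in $\nn Z$ is $c+O(\epsilon)$.

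\subsection{High-level proof of Theorem \ref{main}}

\begin{proposition}[The first scale]\label{first}
$H_n$ is distributed as the completion of a random configuration which, with probability $1-o(1)$, is good of age $0$ and satisfies $M\ge1/\mu$, $\nn S\le\mu M$ and $\Im m_*=(1+o(1))\pi\rho(E)$.
\end{proposition}

\begin{proposition}[Descent]\label{descent}
Let a configuration be good of age $0$, with $M\ge1/\mu$ and $\nn S\le\mu M$. Its completion is distributed as that of a random configuration with the same $s_*,m_*$ which w.o.p.\ is good and satisfies $M<L\lambda_0^{-2}$ and
\begin{equation}\label{final}
S=\kappa\Pi+\frac\theta N\Id+\Phi,\qquad|\kappa|,|\theta|\le\pol,\qquad\nn\Phi+\sup_{\zeta\in\cD}\nn{\Phi(G(\zeta))}\le M^{-50},
\end{equation}
with $\kappa,\theta$ real.
\end{proposition}

\begin{proposition}[The last scale]\label{last}
Consider any sequence of good configurations satisfying \eqref{final}. The eigenvalues of their completions, centered at $E$ and multiplied by $N\Im m_*/\pi$, converge to the sine process.
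\end{proposition}

Theorem \ref{main} follows by applying these three propositions in turn and conditioning on the last configuration. They are proved in Sections \ref{firstsec}, \ref{propsec} and \ref{lastsec} respectively.

\section{Expanding the resolvent}\label{expsec}

This section will be used with two choices of parameters. Let $L\ge n^{C_1}$ and $\lambda\le L^{-100}$ be fixed powers of $n$. Let $\|H-E\|\lesssim1$ and $L/N\le t\le1$, and let $W\asymp(|H-E|+t)^{-1}$ be a function of $H$. Consider
$$H':=H+\mathsf D+\sqrt t\sum_ag_aA_a ,$$
where $\mathsf D$ is Hermitian and deterministic. Let $|\Re\zeta'-E|\lesssim t$ and $t/L\lesssim\Im\zeta'\lesssim1$. Let $s$ be a scalar, or a diagonal matrix if $H$ is diagonal, with $\|s\|\lesssim1$ and $\Im s\gtrsim1$. Put
\begin{gather*}
G:=(H-\zeta'-ts)^{-1},\quad G':=(H'-\zeta')^{-1},\quad\Gamma:=\Im(\zeta'+ts),\\
U:=W^{-1/2}GW^{-1/2},\qquad U':=W^{-1/2}G'W^{-1/2}.
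\end{gather*}
Then $\|U\|\lesssim1$. We assume that
\begin{equation}\label{hyp}
\begin{gathered}
\|\cC(U)\|,\ \|\cC(1)\|,\ \|\tilde\cS\|,\ \|\cS(U)-tsW\|,\ \|W^{1/2}\mathsf DW^{1/2}\|\lesssim\lambda,\\
\cS(1)\lesssim tW+\lambda .
\end{gathered}
\end{equation}
Everything below also holds for adjoints and transposes. Operator estimates refer to $\|\cdot\|_D$ with $D\le L^3$ unless they are stated to hold w.o.p. Our products raise degrees by at most a constant times $L^2$.

Let $b:=\sum_aT_a\partial_a$, $X:=b+b^*$ and $B:=tsW+W^{1/2}\mathsf DW^{1/2}$. Then $U'=(U^{-1}+X+B)^{-1}$, so that
\begin{equation}\label{resid}
U'-U=-U(X+B)U'.
\end{equation}
The commutation relations give
\begin{equation}\label{ccr}
bYb^*=\cS(Y)+\nabla^*\cC(Y)\nabla .
\end{equation}
Hence $\Delta:=bUb^*-B$ satisfies $\|\Delta\|_D\lesssim(D+1)\lambda$. Put
$$V:=-Ub^*,\qquad\tilde V:=-bU,\qquad R:=\sum_{j\le L^2}V^j,\qquad\tilde R:=\sum_{j\le L^2}\tilde V^j.$$
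For a formal variable $u$,
\begin{equation}\label{factor}
U^{-1}+uX+u^2B=(1-u\tilde V)U^{-1}(1-uV)-u^2\Delta .
\end{equation}
Write the inverse of \eqref{factor} as $\sum_ju^jU_j^\circ$. The left side shows that $U^\circ_j$ is multiplication by a polynomial in $g$ of degree at most $j$. The right side shows that it is the sum of the words
\begin{equation}\label{words}
V^{i_0}U\tilde V^{l_0}\,\Delta\,V^{i_1}U\tilde V^{l_1}\cdots\Delta\,V^{i_r}U\tilde V^{l_r},\qquad2r+\sum_p(i_p+l_p)=j .
\end{equation}

\begin{lemma}[Expansion]\label{expand}
\begin{itemize}
\item[(i)] There is $q<1$ with $1-q\gtrsim1/L$ such that $\|V^j\|_D,\|\tilde V^j\|_D\lesssim q^j$ whenever $D+j\le L^4$.
\item[(ii)] For every $C$, $U'=\sum_{j\le L^2}U_j^\circ+O(N^{-C})$, both as operators and w.o.p. Moreover $U'=RU\tilde R+O(\pol\lambda)$ as operators.
\item[(iii)] With probability at least $1-e^{-n^4}$, for all non-real $\zeta$,
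$$\|W^{-1/2}(H'-\zeta)^{-1}W^{-1/2}\|\lesssim(t+|\zeta-E|)/|\Im\zeta| .$$
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta:=L^5\lambda$ and $y:=\Im\zeta'$. Since $U^*\Gamma WU=\Im U$, \eqref{hyp} and \eqref{ccr} give
$$V^*\Gamma WV=(\Gamma-y)W+O(\delta),\qquad V^*V\lesssim bb^*\lesssim tW+\delta .$$
We have $\Gamma\asymp t+y$ and $y/(t+y)\gtrsim1/L$. So the matrix $\Lambda:=\frac t{t+y}\Gamma W+\sqrt\delta$ satisfies $V^*\Lambda V\le q^2\Lambda$ and $V^*V\lesssim\Lambda\lesssim1$. This bounds $V^j$. The same argument applies to $\tilde V^*=-U^*b^*$, proving (i).

Summing \eqref{words} gives $\|U_j^\circ\|_D\le\pol q^j$ for $j\le L^2$, and the words containing $\Delta$ contribute $O(\pol\lambda)$. With $J=\lfloor L^2\rfloor$,
$$(U^{-1}+X+B)\sum_{j\le J}U_j^\circ=1+(X+B)U_J^\circ+BU^\circ_{J-1}.$$
Since $\|U'\|\le N^{O(1)}$ always, (ii) follows, using Lemma \ref{transfer}.

For (iii), let $W_y:=(|H-E|+y)^{-1}$ with $y\ge t$, and $w:=(W_y/W)^{1/2}\lesssim1$. Then $wbw^2b^*w\lesssim t/y+\delta$. By Lemma \ref{transfer}, $\|W_y^{1/2}(H'-H)W_y^{1/2}\|\le1/10$ for some $y_0\asymp t$, and therefore for all $y\ge y_0$. A Neumann series gives $\Im(H'-E-iy)^{-1}\lesssim W_y\lesssim W$, and the same bound for plus or minus the real part. Take $y=y_0+|\zeta-E|$. For real $x$,
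$$\Big|\frac1{x-\zeta}-\frac1{x-E-iy}\Big|\le\frac{Cy}{|\Im\zeta|}\Im\frac1{x-E-iy},$$
which gives the claim.
\end{proof}

We next describe the words in $\cC(U')$ and $\cS(U')-tsW$. Each is a word \eqref{words} preceded by an \emph{open letter} $\mathbf T:=\sum_aT_a\otimes e_a$ and followed by an open letter $\mathbf T^*$. The two act on different copies of $\C^d$ for $\cC$, and on the same copy for $\cS$. Read words from right to left. Call $b^*,\mathbf T$ \emph{ascending} and $b,\mathbf T^*$ \emph{descending}. A \emph{peak} is a factor $\Delta$, or an ascending letter followed by $U$ and then a descending letter. Each peak is a sum of at most two of
\begin{equation}\label{peaks}
\cC(U),\quad\cC(U)\nabla,\quad\nabla^*\cC(U),\quad\nabla^*\cC(U)\nabla,\quad\cS(U)-tsW,\quad\cS(U)-B,
\end{equation}
and so has norm $\lesssim(D+1)\lambda$. Every word contains a peak. Hence, w.o.p.,
\begin{equation}\label{crude}
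\|\cC(U')\|+\|\cS(U')-tsW\|\le\pol\lambda .
\end{equation}

Now take two resolvents $U_1',U_2'$ acting on the two factors of $\C^N\otimes\C^N$, the second transposed. Put $\cG:=U_1'U_2'$ and $\cN:=R_1R_2U_1U_2\tilde R_1\tilde R_2$.

\begin{lemma}[Two resolvents]\label{ladder}
Let $\epsilon\ge\lambda$. Suppose $\cS=\iota\cK\iota^*+O(\epsilon)$, where $\iota$ is an isometry into the space of matrices and $\|\cK\|\lesssim1$. Suppose $b_iU_i\iota$ and $b_iU_i^*\iota$ are $O(\pol\epsilon)$ for $i=1,2$. Then
$$\cG=\cN+\cG\iota\cK\iota^*\cN+O(\pol\epsilon),\qquad\iota^*\cN\iota=\iota^*U_1U_2\iota+O(\pol\epsilon).$$
If instead neither factor is transposed, then $\cG=\cN+O(\pol\lambda)$.
\end{lemma}

\begin{proof}
We have $[\tilde V_1,V_2]=U_2\cS U_1$. Up to negligible truncation errors, $[\tilde R_1,R_2]=\tilde R_1R_2[\tilde V_1,V_2]R_2\tilde R_1$. So Lemma \ref{expand}(ii) gives
$$\cG-\cN=\cG(1-\tilde V_2)\cS(1-V_1)\cN+O(\pol\lambda).$$
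Both claims follow, because $\tilde V_i\iota$ and $\iota^*V_i$ are $O(\pol\epsilon)$. Without the transpose, $\tilde\cS$ takes the place of $\cS$.
\end{proof}

\section{Good configurations propagate}\label{propsec}

\subsection{One step}

Let $(H,A,t)$ be good with $M\ge L\lambda_0^{-2}$. We construct the next configuration, whose quantities carry primes. Put $t':=t/L$, so that $\tau=t+\tau'$. For $\zeta'\in\cD'$, the map $\zeta\mapsto\zeta'+ts(\zeta)$ sends $\cD$ into itself. By Brouwer's theorem we may choose a \emph{preimage} $\zeta\in\cD$ with $\zeta=\zeta'+ts(\zeta)$. We treat $\bar\zeta'$ by conjugation.

If $M\ge1/\mu$, we first discard a few couplings. Let $\zeta_1,\zeta_2$ range over the preimages of the points $z'+i2^{-l}$ and their conjugates. The real and imaginary parts of the vectors $(\Tr A_aG(\zeta_1)G(\zeta_2))_a$ span a space of dimension $\lesssim1$. Rotate the labels $a$ so that this is a coordinate subspace. Reveal all the remaining noise in these coordinates, call it $\mathsf D$, and delete the corresponding $A_a$. The others satisfy
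\begin{equation}\label{discard}
\Tr A_aG(\zeta_1)G(\zeta_2)=0 .
\end{equation}
If $M<1/\mu$, we discard nothing and set $\mathsf D=0$.

Each deleted $T_a$ has $\|T_a\|^2\le\lambda_1$ and $\|T_a\|_F^2\le\lambda_0M$. Hence (G2) persists, and (G3), (G4) persist with $\lesssim$ in place of $\le$ and with the same $s$. Also, w.o.p., $W^{1/2}\mathsf DW^{1/2}$ has norm $\lesssim\sqrt{\lambda_1}$ and Frobenius norm $\lesssim\sqrt{\lambda_0M}$. We condition on such a $\mathsf D$.

Let $H'$ be as in Section \ref{expsec}. Averaged over $\mathsf D$ and $H'$, the completion of $(H',A,t')$ has the law of the old completion. Since $1=\sum_l\Im U(z+i2^{-l})$, hypothesis \eqref{hyp} holds with $\lambda=\lambda_4$ and $U=U(\zeta)$. Put
$$\Xi:=W^{-1/2}W'^{1/2},\qquad\cJ(Y):=\Xi Y\Xi^*.$$
Then $\Xi\Xi^*=\sum_l\Im U'(z'+i2^{-l})$, which w.o.p.\ has norm $\lesssim L$. The new weighted form of a map $\Phi$ is $L^{-1}\cJ^*\hat\Phi\cJ$.

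\begin{lemma}\label{density}
W.o.p., $\|U'-U\|_F\le\pol\sqrt M$ and $|m'(\zeta')-m(\zeta)|\le\pol\lambda_4$. Moreover $\|\E U'-U\|_F\le\pol\lambda_4\sqrt M$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{resid}, since $\E\|X\|_F^2=\Tr\cS(1)$. By \eqref{crude} and (G4), $\|\cS(U'-U)\|\le\pol\lambda_4$. Pair this with $\omega$ and use \eqref{rankone} and $\Tr\omega\lesssim\sqrt M$. We get $|\langle\omega,U'-U\rangle|\le\pol\lambda_4\sqrt M$, which is the second bound. It also gives $\|\cS(U')-B\|_F\le\pol\lambda_4\sqrt M$. Gaussian integration by parts in \eqref{resid} gives $\E U'-U=U\,\E(\cS(U')-B)U'$, and the third bound follows.
\end{proof}

In particular, \eqref{sizes} holds at the new scale.

\subsection{Frobenius norms contract}

Consider up to four tensor factors, or \emph{legs}. Leg $i$ carries $U_i'=U'(\zeta_i')$ or its transpose, where $\zeta_i'$ or $\bar\zeta_i'$ lies in $\cD'$. A plain leg and a transposed leg together form a copy of the space of matrices.

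\begin{lemma}[Averaged products]\label{avg}
In operator norm,
$$\E\bigotimes_iU_i'=\sum_\pi\ \bigotimes_{\{i,j\}\in\pi}u_{ij}v_{ij}^*\ \otimes\bigotimes_{i\text{ unmatched}}U_i+O(\pol\lambda_4).$$
Here $\pi$ runs over partial matchings of plain legs with transposed legs, $u_{ij}=U_i\omega U_j$, and $\|v_{ij}\|_F\le\pol$. If $|\zeta_i'-\zeta_j'|\gtrsim t/L$, then
\begin{equation}\label{vij}
\|v_{ij}\|_F\lesssim1+t|s(\zeta_i)-s(\zeta_j)|/|\zeta_i'-\zeta_j'| .
\end{equation}
For a fixed unit vector $y$, the form $\langle y,\bigotimes U_i'y\rangle$ is w.o.p.\ within $\pol\sqrt{\lambda_1}$ of its mean.
\end{lemma}

\begin{proof}
By \eqref{weak} and Lemma \ref{expand}(iii), every unit directional derivative of $U'$ has norm at most $\pol\sqrt{\lambda_1}$, outside an event of probability $e^{-n^4}$. The Poincar\'e inequality with $p=n^2$ gives the last assertion.

Apply \eqref{resid} on leg $1$ and integrate by parts. Differentiating leg $1$ produces $\cS(U_1')-B=O(\pol\lambda_4)$. Differentiating leg $j$ produces
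$$(U_1\otimes U_j')\Big(\sum_aT_a^{(1)}\otimes T_a^{(j)}\Big)(U_1'\otimes U_j'),$$
tensored with the other legs. The middle factor is $O(\lambda_1)$ for legs of the same kind, and is given by \eqref{rankone} otherwise. In the second case we obtain a rank one operator made from the random vectors $U_1\omega U_j'$ and $U_j'\omega U_1'$. By the Poincar\'e inequality their covariance operators have norm at most $\pol\lambda_1$. The other legs act on different factors and have norm at most $\pol$. So Cauchy--Schwarz lets us replace both vectors by their means.

The case of one leg gives $\E U'=U+O(\pol\lambda_4)$, and the formula follows by induction. Finally,
$$U_j'\omega U_i'=\frac{U_i'-U_j'}{(\zeta_i'-\zeta_j')\|W\|_F},$$
and the same identity holds without primes. Lemma \ref{density} now gives \eqref{vij}.
\end{proof}

\begin{lemma}[Contraction]\label{contract}
Let $Z$ be a deterministic matrix and $\Phi$ a deterministic self-adjoint map. There are real $\kappa,\theta=O(\nn\Phi)$ such that, w.o.p.,
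$$\nn Z'\le L^{-1/5}\nn Z,\qquad\nn{\Phi-\kappa\Pi-\theta\,\Id/N}'\le L^{-1/5}\nn\Phi .$$
\end{lemma}

\begin{proof}
Let $u_0:=U(z)\omega U(z)^*$, so that $\langle u_0,\omega\rangle\asymp1$. Subtract a scalar from $Z$ to make $W^{1/2}ZW^{1/2}$ orthogonal to $u_0$. Subtract $\kappa\Pi+\theta\,\Id/N$ from $\Phi$ to make $\hat\Phi$ orthogonal to both maps $Y\mapsto u_0\langle u_0,Y\rangle$ and $Y\mapsto u_0Yu_0$. The latter is a real $2\times2$ system with diagonal entries $\asymp1$ and off-diagonal entries $O(1/M)$. So the weighted Frobenius norms of the modified objects are $\lesssim\nn Z$ and $\lesssim\nn\Phi$.

The new squared norms are bounded by quadratic forms of $\Xi\Xi^*$ on two legs, with prefactor $L^{-1}$, and on four legs, with prefactor $L^{-2}$. On leg $p$, use $W'\lesssim\sum_y\Im G'(E+iy)$, where $y\le1$ runs over $2^p16^lt'$, $l\ge0$. Different legs then have $|\zeta_i'-\zeta_j'|\gtrsim y_i+y_j$, so \eqref{vij} applies.

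By (G1), $\|v_{ij}\|_F\lesssim1$ for points in the same half-plane. In opposite half-planes $\|v_{ij}\|_F\lesssim1+t/(y_i+y_j)$. Thus each pair either has $\|v_{ij}\|_F\lesssim\sqrt L$, or has
$$\|v_{ij}\|_F\lesssim L\quad\text{and}\quad\|u_{ij}-u_0\|_F\lesssim L^{-1/2}.$$
By our orthogonality conditions, each term in Lemma \ref{avg} contributes a factor $\lesssim L^{1/2}$ on two legs, and $\lesssim L^{3/2}$ on four. In both cases the squared norm is multiplied by $O(L^{-1/2})$.
\end{proof}

\begin{lemma}[Two conserved quantities]\label{marginal}
W.o.p.,
$$\Tr\cS'(1)/M'\le(1+n^{-2})\Tr\cS(1)/M+\pol\lambda_0.$$
If $M\ge1/\mu$, then also $\nn S'^2\le(1+n^{-2})L^{-2}\nn S^2+\pol$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{avg} with the points defining $W'$, on two legs to each $T_a$ and on four legs to $\cS$. By (G1), the preimage $\zeta_l$ of $z'+i2^{-l}$ lies within $O(L^{-2})\Im\zeta_l$ of $z+i2^{-l}$. Hence $\sum_l\Im U(\zeta_l)\le1+n^{-3}$, which bounds the empty matching.

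On two legs, the other matching is at most $\pol$ times the norm of the Gram matrix. On four legs, a pair may contract the two indices of a single $T_a$. Such terms vanish by \eqref{discard}. In the remaining terms $\cS$ is applied to $u_{ij}$ and to $v_{ij}$. These are at most $\pol$, since $\|\cS\|\lesssim1$.
\end{proof}

\subsection{Long words see only Frobenius norms}

An \emph{ascending run} is a product of boundedly many powers $V^j$ or $(\tilde V^*)^j$ with $j\le L^2$, factors $U$, $U^*$ or $b^*$, and open letters $\mathbf T$. The spectral parameters may vary. Each initial part of a run has norm at most $\pol$. Call the run \emph{long} if it contains at least $n$ letters $b^*$. For a matrix $\Theta$ on $\C^N\otimes\C^r$, put $|\Theta|_*:=(\|\Tr_1\Theta^*\Theta\|/M)^{1/2}$, where $\Tr_1$ is the partial trace over $\C^N$.

\begin{lemma}[Long runs]\label{deep}
Let $Q$ be a long ascending run, and let $\Theta\ge0$ be deterministic.
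\begin{itemize}
\item[(i)] If $Q$ has no open letters, then $\|Q^*\Theta Q\|_D\le\pol|\Theta|_*$.
\item[(ii)] If $\Theta$ acts on $\C^N$ or $\C^N\otimes\C^d$, then $\|Q^*\Theta Q\|_D\le\pol\|\Theta\|_F/\sqrt M$. In the second case the same bound holds for $Q^*\nabla^*\Theta\nabla Q$.
\item[(iii)] If $Z$ is a peak, then $\|ZQ\|_D\le\pol\sqrt{\lambda_3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cS_0:=\cS-\nu\omega\omega^*$, acting on the first factor. By \eqref{grad},
$$b\Theta b^*\le(D+1)\cS(\Theta)\le\pol|\Theta|_*\,1+(D+1)|\cS_0(\Theta)|,$$
where we used $\|\omega\otimes\Tr_1(\omega\Theta)\|\lesssim|\Theta|_*$. Expand $\Theta=\sum_pY_p\otimes\Theta_p$ in an orthonormal basis of matrices. Then $\Tr_1\Theta^*\Theta=\sum_p\Theta_p^*\Theta_p$. So $\cS_0$ multiplies both $|\cdot|_*$ and $\|\cdot\|_F$ by $O(\lambda_2)$. Taking the absolute value preserves both norms.

Now remove the letters of $Q$ one at a time. Each $b^*$ leaves a scalar term of acceptable size, and shrinks the remaining matrix by a factor $\pol\lambda_2\le1/n$. An open letter multiplies its Frobenius norm by $O(1)$, whether or not $\Theta$ acts on the new label, because $\|\cS\|,\|\mathbf T\|\lesssim1$. After $n-1$ letters $b^*$ the remainder is negligible, since $\|\Theta\|\le N|\Theta|_*$. This proves (i) and the first part of (ii). For the second part, move $\nabla$ through $Q$ using $\nabla b^*=b^*\nabla+\mathbf T$, and apply the first part to each of the at most $\pol$ terms.

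For (iii), note that $\cC(U)^*\cC(U)=\cS(U^*\mathbf T\mathbf T^*U)$. The contribution of $\nu\omega\omega^*$ has norm $\lesssim\|\omega\|^2\nn S\lesssim\lambda_0$. The rest has Frobenius norm $\lesssim\lambda_2\|\cS(1)\|_F\le\pol\lambda_2\sqrt M$, by (G2). The last two matrices in \eqref{peaks} have Frobenius norm $\lesssim\lambda_3\sqrt M$. So (ii) applies to every peak.
\end{proof}

\subsection{Operator norms contract}

\begin{lemma}\label{step}
W.o.p.\ the new configuration satisfies all conditions of Definition \ref{good} with the age increased by one, except possibly the bound $\nn S'\le\lambda_0M'$.
\end{lemma}

\begin{proof}
\emph{Condition (G3).} We have $\Tr_1\cS^2=\sum\Tr(T_aT_{a'})T_a^TT_{a'}^T\lesssim\lambda_0M$. Hence $|\hat\Psi|_*\lesssim\sqrt{\lambda_0}$, and the same holds with the two factors exchanged. Let $Z:=|\hat\Psi|^{1/2}$. The operators $V_1$ and $V_2$ commute. In $ZR_1R_2$, the terms $ZV_1^iV_2^j$ with $i,j<n$ sum to $O(\sqrt{\lambda_1})$. The others sum to at most $\pol\lambda_0^{1/4}$, by Lemma \ref{deep}(i). Treating $\tilde R_1\tilde R_2Z$ by adjoints, we get $\|Z\cN Z\|_D\lesssim\lambda_1$.

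By \eqref{weak}, Lemma \ref{ladder} applies with $\iota=\omega$, $\cK=\nu$ and $\epsilon=\lambda_4$. Put $p:=\nu\langle\omega,U_1U_2\omega\rangle$ and $\gamma:=\nu\omega^*\cG\omega$. Up to $O(\pol\lambda_4)$, the lemma gives $(1-p)(1+\gamma)=1$ and $\omega^*\cG=(1+\gamma)\omega^*\cN$. Therefore
$$\cN=\cG-\nu(1-p)\cG\omega\omega^*\cG+O(\pol\lambda_4).$$
The main term on the right is a multiplication operator. By Lemmas \ref{transfer} and \ref{expand}(ii), $Z\cG Z$ is w.o.p.\ within $O(\lambda_1)$ of a matrix of rank one.

Now $\cJ\cJ^*$ is a combination of $\lesssim1$ operators $\cG$. So all but $\lesssim1$ singular values of $Z\cJ$ are $O(\sqrt{\lambda_1})$. Thus $L^{-1}\cJ^*\hat\Psi\cJ$ splits spectrally into a part of norm $O(\lambda_1/L)$ and a part of Frobenius norm at most $\pol\lambda_1$. Put the first part into $\Psi'$ and the second into $\Phi'$. Apply Lemma \ref{contract} to the old $\Phi$. The resulting multiple of $\Id$ has weighted operator norm $O(\lambda_2/M')$, and goes into $\Psi'$. This gives the new decomposition. The same argument without transposes gives $\|\tilde\cS'\|\lesssim\lambda_1/L$.

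\emph{Condition (G4).} By \eqref{rankone} and Lemmas \ref{density} and \ref{contract},
$$\nn{S(G')}'\le\nn{S(G)}'+\pol\nn{S(G'-G)}\lesssim L^{-1/5}\lambda_3+\pol\lambda_2 .$$
Next let $Z$ be $\cC(U')$ or $\cS(U')-ts(\zeta)W$. Let $U''$ be any other weighted resolvent of $H'$ with parameter in $\cD'$, or its adjoint. We claim that w.o.p.
\begin{equation}\label{twopeaks}
\|ZU''Z^*\|\lesssim\lambda_4^2 .
\end{equation}
Expand the three resolvents by Lemma \ref{expand}(ii), and group terms by the total index $j$. Each group is a polynomial in $g$, and each of its words has at least two peaks.

If $j\le10n$, we apply Lemma \ref{transfer} with $D\le10n^6$. At this degree each peak is $O(\lambda_4)$, and there are $n^{O(r)}$ words with $r$ peaks. These groups contribute $O(\lambda_4^2)$.

If $j>10n$, we take $D=L^3$. Words with three or more peaks contribute at most $\pol\lambda_4^3$. A word with exactly two peaks consists of an ascent, a peak, a descent, an ascent, a peak and a descent. One of the four runs is long, and it is adjacent to a peak. By Lemma \ref{deep}(iii) or its adjoint, these words contribute at most $\pol\sqrt{\lambda_3}$. This proves \eqref{twopeaks}.

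Summing over $U''$ gives $\|Z\Xi\|\lesssim\lambda_4$, and so $\|L^{-1}\Xi^*Z\Xi\|\lesssim L^{-1/2}\lambda_4$. This is the required bound on the new crossing. By the remark after \eqref{rankone}, it also gives $s'(\zeta')=s(\zeta)+O(L^{-1/2}\lambda_4)$ and the remaining bound in (G4).

\emph{Conditions (G1) and (G2).} The values of $s$ and $m$ have changed by at most $\pol\lambda_4$. Also $\Im\zeta\le\Im\zeta'+Kt$ and, w.o.p., $\|H'-H\|\lesssim\sqrt t$. These changes, and that of $\Tr\cS(1)/M$ in Lemma \ref{marginal}, are absorbed by $c_{j+1}-c_j$.
\end{proof}

\subsection{Proof of Proposition \ref{descent}}

Repeat the step until $M<L\lambda_0^{-2}$. This takes at most $n$ steps. While $M\ge1/\mu$, Lemma \ref{marginal} gives $\nn S'\le2\mu M'+\pol\le\lambda_0M'$. So the configurations stay good, and $\nn S\le\pol$ when $M$ first drops below $1/\mu$.

From then on $S$ does not change. Put $\Phi_0:=S$, and use Lemma \ref{contract} to define $\Phi_{i+1}:=\Phi_i-\kappa_i\Pi-\theta_i\Id/N$. Measured at the $i$-th of the remaining scales, $\nn{\Phi_i}\le\pol L^{-i/5}$, and the same bound holds for $|\kappa_i|,|\theta_i|$. Since $\nn\Pi\asymp\nn{\Id/N}\asymp1$ at every scale, $\nn S\le\pol$ persists and the configurations stay good.

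Let $\vartheta_i:=\sup_\zeta\nn{\Phi_i(G(\zeta))}$ at the $i$-th scale, so that $\vartheta_0\le\lambda_3$. Splitting $G'=G+(G'-G)$ and using Lemmas \ref{density} and \ref{contract}, we get $\vartheta_{i+1}\le L^{-1/5}\vartheta_i+\pol\nn{\Phi_i}$. Hence $\vartheta_i\le\pol L^{-i/5}$. At the end $L^{-i}\le L^2\mu\lambda_0^{-2}$, and \eqref{final} follows. \qed

\section{Replacement by GUE at the last scale}\label{lastsec}

We prove Proposition \ref{last}. The map $\Phi$ preserves Hermitian matrices, and $\|\Im U(z)\|_F\lesssim\sqrt M$. So there is a \emph{real} $c$ with
\begin{equation}\label{creal}
\|\hat\Phi(U(z))-tcW\|_F\le M^{-49}.
\end{equation}
Then $s(z)=\kappa m(z)+c+O(\pol/M)$. In particular $\kappa\asymp1$ and $|c|\lesssim1$.

The term $\theta\,\Id/N$ corresponds to a random scalar shift. We first bound its negative part $\theta_-$. For $Y:=\Im G(E+iLt)$,
$$0\le\sum_a(\Tr A_aY)^2=\frac\kappa N\Tr Y^2+\frac\theta N(\Tr Y)^2+O(M^{-48}/t).$$
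Since $\Tr Y\asymp N$ and $\Tr Y^2\lesssim N/(Lt)$, we get $\tau\theta_-/N\lesssim L^{-1}N^{-2}$. A shift with this variance is negligible compared with the level spacing.

Let $Y_{\rm GUE}$ be as in Theorem \ref{joh}, and let $g_0$ be a further standard gaussian. For $0\le u\le1$ put
\begin{multline*}
H^u:=H+\sqrt{u\tau}\sum_ag_aA_a+\sqrt{(1-u)\tau\kappa}\,Y_{\rm GUE}\\
+\sqrt{\tau((1-u)\theta+\theta_-)/N}\,g_0-(1-u)\tau c .
\end{multline*}
Then $H^1$ is the completion, up to a negligible shift. The $u$-derivatives of the covariance map and of the mean are $\tau\Phi$ and $\tau c$.

Lemma \ref{expand}(iii) holds w.o.p.\ for $H^u$, with the same proof. Indeed, the scalar terms are $O(t)$, and the standard norm bound for gaussian matrices gives
$$\tau\kappa\|W_y^{1/2}Y_{\rm GUE}W_y^{1/2}\|^2\lesssim t\|W_y\|N^{-1}\Tr W_y\lesssim t/y.$$
Also $\|W^{1/2}(H^u-H)W^{1/2}\|_F\le\pol\sqrt M$ w.o.p.

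Put $\rho_*:=\Im m_*/\pi$ and $G^u:=(H^u-E-w/(N\rho_*))^{-1}$, with $w$ in a bounded set. The weighted norm of $G^u$ is $\lesssim M/|\Im w|$. By the resolvent identity, \eqref{final} and \eqref{creal},
\begin{gather*}
N^{-1}\|W^{-1/2}(G^u)^2W^{-1/2}\|_F\le M^2/|\Im w|^2,\\
t\|W^{1/2}(\Phi(G^u)-c)W^{1/2}\|_F\le M^{-45}/|\Im w| .
\end{gather*}
Let $f\ge0$ be smooth and compactly supported. Express $\Tr f(N\rho_*(H^u-E))$ by the Helffer--Sj\"ostrand formula, using an extension with $|\bar\partial\tilde f(w)|\le C|\Im w|^4$. By gaussian integration by parts, the $u$-derivative of $\E\exp(-\Tr f(N\rho_*(H^u-E)))$ is controlled by integrals against $|\bar\partial\tilde f|$ of
$$\frac\tau N\Tr\big[(\Phi(G^u)-c)(G^u)^2\big]\quad\text{and}\quad\frac\tau{N^2}\Tr\big[\Phi\circ\big((G^u_1)^2\otimes((G^u_2)^2)^T\big)\big].$$
The preceding bounds show that this derivative is $O(M^{-40})$. So it suffices to treat $H^0$.

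Condition on $g_0$. We must study $H+\sqrt{\tau\kappa}\,Y_{\rm GUE}$ at an energy $E'=E+\tau c+O(\pol\tau/\sqrt M)$. By (G1), the map $\zeta\mapsto E'+\tau\kappa m(\zeta)$ sends the disc $|\zeta-z|\le\tau/L$ into itself. At a fixed point $\zeta$ we have $\Im m(\zeta)=(1+o(1))\Im m_*$. With $y=\Im\zeta$, (G1) also gives
$$3y^2\Tr(\Im G(\zeta))^2\ge Ny\big(\Im m(\zeta)-\tfrac12\Im m(\zeta+iy)\big)\gtrsim M .$$
Theorem \ref{joh} completes the proof. \qed

\section{Resonances of the classical energy}\label{classical}

In this section $O(\cdot)$ has its usual meaning, and constants may depend on $k$ unless they are called absolute. Let $t$ be a number between $n^{-2\beta}/2$ and $n^{-2\beta}$. Put
$$W:=(|H_0-E|+t)^{-1},\qquad u_0:=n^{2.01},\qquad u_1:=n^{\alpha+1}.$$
Let $H_0^\flat$ be $H_0$ without its cubic part. Write $x^I$ for $x$ with the spins in $I$ flipped. The symbol $\E_I$ averages over tuples of $\ell$ distinct sites, where $k/3\le\ell\le k$. For $\ell=k$ we write $\cA f(x):=\E_If(x^I)$.

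With probability $1-o(1)$, we have $\sum|h_i|\ge n/3$, $\|(J_{ij})\|=O(\sqrt n)$ and $|H_0-H_0^\flat|\le n^{3-\alpha}$. We restrict to this event. Then $H_0(x)=h\cdot x+O(n^{-1/2})$ uniformly in $x$.

\subsection{Resonances are equidistributed}

Fix $x\in\{\pm1\}^n$, and possibly a second configuration $x'\ne x$. Split all but at most four sites into \emph{blocks} $\{i,\bar i\}$, leaving at least one site over. If $x'$ is present, make $x_ix_i'$ constant on each block, and leave over a site for each value that $x_ix_i'$ takes. For a pair of blocks $\pi$, put
$$\psi_\pi(y):=(x_iy_i-x_{\bar i}y_{\bar i})(x_jy_j-x_{\bar j}y_{\bar j}).$$
Thus $\psi_\pi(x^I)=\pm4$ if $I$ contains exactly one site of each block of $\pi$, and it vanishes otherwise. The $\psi_\pi$ are orthogonal directions in the space of quadratic couplings. Let $\xi_\pi$ be the coordinates of $(J_{ij})$ along them.

\begin{lemma}\label{osc}
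Let $|\varphi_I|\le1$. With probability at least $1-n^{-n}$, each of the following has modulus at most $n^{-k/200}$:
\begin{itemize}
\item[(i)] $\E_I\varphi_Ie^{iuH_0(x^I)}$, if $|u|\ge u_0$ and $\varphi$ does not depend on the $\xi_\pi$;
\item[(ii)] the same average, if $|u|\ge u_1$ and $\varphi$ does not depend on the $J_{ijl}$;
\item[(iii)] $\E_Ie^{iuH_0(x^I)+iu'H_0(x'^I)}$, if $\max(|u|,|u'|)\ge u_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Expand the $2n$-th absolute moment as an average over $2n$ tuples. In each tuple mark $\lfloor\ell/2\rfloor$ disjoint pairs of positions. This gives $p\ge nk/4$ marked pairs. Call a marked pair \emph{private} if its entries lie in two distinct blocks, no other entry of its tuple lies in these blocks, and no other tuple meets both.

A failure to be private is witnessed by at most two other entries. Suppose at least $p/2$ pairs fail. Selecting each marked pair with probability $1/2$, we find a set of at least $p/16$ failing pairs whose witnesses lie outside the set. For a given set, reveal the outside entries first. Each pair in the set then fails in this way with conditional probability $O(1/n)$. So this case has probability at most $2^pO(1/n)^{p/16}$.

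Otherwise there are at least $p/2$ private pairs. In (i), integrate over the corresponding variables $\xi_\pi$. Each affects exactly one tuple, and gives a factor at most $\exp(-cn^{0.02})$. In (ii), use the cubic directions $\psi_\pi(y)y_l$, with $l$ left over. In (iii), the value of such a direction at $x'^I$ is a sign $\epsilon$ times its value at $x^I$. Both signs occur as $l$ varies, unless $x'=-x$. In that case the cubic direction has sign $-1$ and $\psi_\pi$ has sign $+1$. Choose $\epsilon$ with $|u+\epsilon u'|\ge u_1$.

In all cases the moment is at most $n^{-p/20}$, and Markov's inequality concludes.
\end{proof}

A union bound makes the lemma uniform in $x,x'$ and in $|u|,|u'|\le n^k$. By Esseen's concentration inequality, for $y,y'\ge t$,
\begin{gather*}
\P_I(|H_0(x^I)-E|\le y)=O(u_0y),\\
\P_I(|H_0(x^I)-E|\le y,\ |H_0(x'^I)-E|\le y')=O(u_1^2yy').
\end{gather*}
Put $L_0:=\lambda_1^{-20}$ and $R_0:=L_0^{C_3}$. Define the \emph{shell} $\Omega_0:=\{x\in\Omega:|H_0(x)-E|\le R_0t\}$. Dyadic summation gives, for all $x\ne x'$,
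\begin{equation}\label{upper}
\begin{gathered}
\E_IW(x^I)\lesssim1,\qquad t\,\E_IW(x^I)^2\lesssim1,\qquad t\cA(W^21_{\Omega\setminus\Omega_0})\lesssim R_0^{-1},\\
\E_IW(x^I)W(x'^I)\lesssim u_1^2 .
\end{gathered}
\end{equation}

Put $\lambda:=R_0^{-10}$ and
$$s^0_\zeta(x):=i\int_0^{u_0}\cA\big(e^{-iu(H_0^\flat-\zeta)}\big)(x)\,du .$$
On $\Im\zeta\ge0$ this function is bounded by $u_0$ and is $u_0^2$-Lipschitz. Let $s$ be any function not depending on the $J_{ijl}$, with $|s|\lesssim1$ and $\Im s\gtrsim1$. Then, w.o.p.,
\begin{equation}\label{dyson}
\cA\big((H_0-\zeta-ts)^{-1}\big)=s_\zeta^0+O(\lambda).
\end{equation}
To see this, write the resolvent as $i\int_0^\infty e^{-iu(H_0-\zeta-ts)}du$. The range $u\ge u_1$ is negligible by Lemma \ref{osc}(ii) and the decay of the integrand. For $u\le u_1$ we drop $ts$, at a cost $\lesssim tu_1^2$. The range $[u_0,u_1]$ is then negligible by Lemma \ref{osc}(i). For $u\le u_0$ we drop the cubic part, at a cost $u_0^2n^{3-\alpha}$.

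Let $m_*$ be the average of $s_E^0$ over $\Omega$. We claim that with probability $1-o(1)$,
\begin{equation}\label{dos}
\Im m_*=(1+o(1))\pi\rho(E).
\end{equation}
Averaging over $h$, the mean square of $N^{-1}\sum_\Omega e^{-iuH_0^\flat}$ is at most $2(\frac12+|\frac{\sin2u}{4u}|)^n$. So frequencies above $n^{-1/2}\log n$ are negligible. Below this threshold the quadratic part is negligible, and the average of $e^{-iuh\cdot x}$ is $\prod\cos(uh_i)+O(|u|^n)$. Since $n^{-1}\sum h_i^2\to1/3$, \eqref{dos} follows. Together with \eqref{upper} and \eqref{dyson} for $s=i$, it gives $\sum_{\Omega_0}tW^2\asymp N$.

\subsection{Every configuration near the shell has many resonances}

\begin{lemma}\label{lower}
Let $C$ be an absolute constant. With probability $1-o(1)$, for every $x\in\{\pm1\}^n$ with $|H_0(x)-E|\le C$ and every set $B$ of at most $3k$ sites,
$$\P_I\big(I\cap B=\emptyset,\ |H_0(x^I)-E|\le t\big)\ge c_kt .$$
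\end{lemma}

\begin{proof}
It suffices to bound the failure probability by $O(4^{-n})$ for fixed $x,B$. Let $\eta_i:=H_0^\flat(x^{\{i\}})-H_0^\flat(x)=-2h_ix_i+o(1)$. Then
\begin{equation}\label{taylor}
H_0(x^I)=H_0(x)+\sum_{i\in I}\eta_i+4n^{-2}\sum_{\{i,j\}\subset I}J_{ij}x_ix_j+O(n^{3-\alpha}).
\end{equation}
Since $h\cdot x=o(n)$, at least $n/20$ of the $\eta_i$ exceed $1/20$, and at least $n/20$ are below $-1/20$. Choosing signs greedily gives the following \emph{steering} property. For any target of modulus at most $j/20$, a proportion $c_j>0$ of all $j$-tuples have $\sum\eta_i$ within $3$ of the target.

\emph{Step 1.} We find a set $\mathcal P$ of at least $c_0n^2$ pairs $(i,j)$ whose sums $\eta_i+\eta_j$ are $n^{-2}$-separated, where $c_0>0$ is absolute. Given the $J_{ij}$, the $\eta_i$ are independent with density at most $1/4$. So, except with probability $n^{-cn}$, some $\lceil n/4\rceil$ of the values $\eta_i$ with $i\le n/2$ are $n^{-2}$-separated. Reveal the $\eta_j$ with $j>n/2$ in turn. While $|\mathcal P|<c_0n^2$, Markov's inequality shows that each contributes $n/8$ new separated sums with conditional probability at least $1-c_0$. Failure therefore has probability at most $2^nc_0^{n/4}\le4^{-n}$.

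\emph{Step 2.} The sum attached to a uniform element of $\mathcal P$, smoothed over an interval of length $n^{-2}$, is bounded by $7$ and has density at most $1/c_0$. By the local limit theorem for bounded densities, there is an absolute $r\ge3$ such that the sum of $r$ independent copies has density bounded below within distance $5$ of its mean.

Let $\mathcal T$ be the set of tuples consisting of $\ell-2r$ arbitrary sites and $r$ pairs from $\mathcal P$, subject to $|H_0(x)+\sum\eta_i-E|\le(r+1)n^{-2}$. Since $k$ is large, steering gives $|\mathcal T|\ge cn^{\ell-2}$. Prescribing $j\le2$ entries leaves one pair untouched, and this pair has $O(1)$ choices once the rest is known. So at most $O(n^{\ell-2-j})$ tuples remain. We may therefore delete the tuples that meet $B$, contain a leftover site, or meet a block twice. Each pair of sites lies in a proportion $O(n^{-2})$ of $\mathcal T$.

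\emph{Step 3.} The $\psi_\pi$ vanish at $x$ and at its neighbours, so $\mathcal T$ does not depend on the $\xi_\pi$. Condition on everything else. The other part of $(J_{ij})$ has sum of squares $O(n^2)$. By Step 2 it contributes $O(n^{-2})$ to \eqref{taylor} for at least half of $\mathcal T$. The $\xi_\pi$ contribute a centered gaussian with standard deviation of order $n^{-2}$.

Let $0\le\chi\le1$ be a smooth bump on $[-1,1]$, and let $\chi_t:=t^{-1}\chi(\cdot/t)$. The average of $\chi_t(H_0(x^I)-E)$ over $\mathcal T$ has expectation at least $cn^2$. Split $\chi_t$ at frequency $u_0$. The high-frequency part and its expectation are negligible, by Lemma \ref{osc}(i). The low-frequency part of $\chi_t$ is $O(u_0^2)$-Lipschitz. By Step 2, its average over $\mathcal T$ is therefore $O(u_0^2n^{-3})$-Lipschitz in $(\xi_\pi)$. By gaussian concentration this average is at least $cn^2/2$, except with probability $\exp(-cn^{1.96})$. Multiplying by $|\mathcal T|/n^\ell$ proves the lemma.
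\end{proof}

\subsection{The shell is well connected}

\begin{lemma}[Poincar\'e inequality]\label{poincare}
With probability $1-o(1)$, if $w\asymp tW^21_{\Omega_0}$, then for all $f$,
$$\frac1N\sum_{y,y'}w(y)w(y')|f(y)-f(y')|^2\lesssim\sum_{y,y'}\cA(y,y')w(y)w(y')|f(y)-f(y')|^2 .$$
\end{lemma}

\begin{proof}
Put $\ell:=k/2-1$. Draw $y,y'$ independently with probabilities proportional to $w$. We join them by a random path in $\Omega_0$.

Flip a uniformly random $(\ell+2)$-set in $y$, among those that change $H_0$ by at most $4$. These form a positive proportion, by steering. Call the result $x$, and define $x'$ likewise. By \eqref{upper}, their point probabilities are $\lesssim1/N$. Order the sites where $x$ and $x'$ differ by Theorem \ref{ms}, with weights $-2h_ix_i$, and flip them two at a time. This gives a path $x=x_0,\dots,x_p=x'$ on which $|H_0-E|$ is bounded by an absolute constant. For uniform endpoints and a uniform ordering, $x_j$ would be uniform in its parity class. So each $x_j$ has point probabilities $\lesssim1/N$.

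Now choose $\ell$-sets $I_0,\dots,I_p$ in turn. The set $I_j$ must avoid $I_{j-1}$, the sites flipped in the steps adjacent to $x_j$, and the two initial sets. Subject to this, its probability is proportional to $w(x_j^{I_j})$. By Lemma \ref{lower}, this conditional probability is $\lesssim n^{-\ell}w(x_j^{I_j})$.

Consecutive points of $y,x_0^{I_0},\dots,x_p^{I_p},y'$ differ in exactly $k$ sites. Each step equals a given edge $(v,v')$ with probability $\lesssim N^{-1}\cA(v,v')w(v)w(v')$. Apply Cauchy--Schwarz along the path and take expectations.
\end{proof}

\section{A good configuration occurs at the first scale}\label{firstsec}

We prove Proposition \ref{first}. Fix classical couplings for which the conclusions of Section \ref{classical} hold. Put $A_a:=P_a/\sqrt d$. Define $t$ and $t':=t/L_0$ by $n^{-2\beta}=t+t'/(1-1/L)$, and let $H':=H_0+\sqrt t\sum g_aA_a$. The completion of $(H',A,t')$ is $H_n$. Primes refer to this configuration.

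We use Section \ref{expsec} with $H=H_0$, $\mathsf D=0$, the weight $W$ of Section \ref{classical}, and the parameters $(L_0,\lambda)$. In this section $\pol$ is an absolute power of $L_0$. We write $\approx$ for equality up to $O(\pol R_0^{-1/2})$.

\subsection{The expansion applies}

Let $s_\zeta(x):=s_\zeta^0(x)$ if $|H_0^\flat(x)-E|\le1$, and $s_\zeta(x):=i$ otherwise. By \eqref{dyson} with $s=i$ and Lemma \ref{lower}, $\Im s_E\ge c_k$. For $|\Re\zeta-E|\lesssim t$, the Lipschitz bound extends this to $\Im\zeta\le n^{-5}$. Since $y\Im(x-iy)^{-1}$ increases with $y$, \eqref{dyson} then gives $\Im s_\zeta\ge n^{-6}$ for $\Im\zeta\le2$. By \eqref{dos}, the same lower bound holds for the average of $s^0_\zeta$ over $\Omega$.

The map $S$ acts as $\cA$ on diagonal matrices, and preserves the off-diagonal ones. Schur's test and the last bound in \eqref{upper} show that $\cS$ has norm $\lesssim tu_1^2\le\lambda$ on off-diagonal matrices. The same bound holds for $\tilde\cS$. Here the vectors $e_x\otimes e_x$ do not contribute, because $\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y$ annihilates two equal spins.

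Now let $Y$ be diagonal with $\|Y\|\lesssim1$. Let the labels $a,a'$ flip the sets $I,I'$. The entry of $\cC(Y)$ from $(x,a)$ to $(x^{I\triangle I'},a')$ has modulus
$$\lesssim\frac td\big(W(x^{I'})W(x^{I\triangle I'})\big)^{1/2}\big(W(x)W(x^{I'})\big)^{1/2}.$$
Sum the first product over $a'$ with the input fixed, and the second over $a$ with the output fixed. Schur's test gives $\|\cC(Y)\|\lesssim tu_1^2$. With \eqref{upper} and \eqref{dyson}, this verifies \eqref{hyp} for $s=s_\zeta$.

By \eqref{weak}, $\tilde Ve_x$ and $V^*e_x$ are $O(\pol\sqrt\lambda)$. So Lemma \ref{expand} and \eqref{resid} give, w.o.p.,
\begin{equation}\label{diag}
|G'_{xx}-G(x)|\le\pol\sqrt\lambda\,W(x),\qquad\|U'-U\|_F\le\pol\sqrt{Nt}.
\end{equation}
Averaging \eqref{dyson} over $\Omega$ now gives (G1) for $m'$. The bound on $\|H'-E\|$ is clear.

For any admissible choice of $s_*$ we have $W'\asymp(|H'-E|+t')^{-1}$ and $\|\Xi\|^2\lesssim L_0$. The bounds on $\tilde\cS'$ and on the new crossing follow from \eqref{hyp} and \eqref{crude}. Splitting $W'$ into its diagonal and off-diagonal parts and using \eqref{diag}, we get
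$$\Tr\cS'(1)/M'=N^{-1}\Tr W'S(W')\lesssim1+\pol\lambda .$$
The $P_a$ are orthogonal, so $\nn S'/M'\lesssim t'^{-2}d^{-1/2}$. This is at most $\mu$ when $k$ is large. It remains to treat $s'$, the decomposition in (G3), and the first two bounds in (G4).

\subsection{The walk on the shell}

In this subsection and the next two, $G$ refers to $\zeta=E+iy$, where $y:=t/\varrho$ and $\varrho:=L_0^{3/4}$. On $\ell^2(\Omega_0)$ put
$$F:=t|G|\cA|G|,\qquad v:=\Gamma|G|,\qquad\phi:=G^2/|G|^2 .$$

\begin{lemma}\label{gap}
The largest eigenvalue $\mu_1$ of $F$ satisfies $1-\mu_1\asymp1/\varrho$. For an absolute $C$, all other eigenvalues have modulus at most $1-n^{-C}$, and $\|F\phi F\|\le1-n^{-C}$. The Perron unit vector $v_1\ge0$ is within $O(\varrho^{-1/2})$ of $v/\|v\|$.
\end{lemma}

\begin{proof}
By \eqref{upper} and \eqref{dyson}, $Fv=|G|(\Gamma-y+O(t/R_0))$. This gives the first claim, and shows that $Fv\le v$ entrywise. Hence, with $w:=\Im G\,1_{\Omega_0}$,
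$$\langle vf,(1-F)vf\rangle\ge\frac t2\sum_{x,x'}\cA(x,x')w(x)w(x')|f(x)-f(x')|^2 .$$
Since $v^2\asymp tw$, Lemma \ref{poincare} gives the gap below $\mu_1$, and with it the approximation to $v_1$.

The eigenvalues of $\cA$ are values of a Krawtchouk polynomial of even degree $k$, with leading coefficient of order $n^{-k}$. By the three-term recurrence its roots lie in $[-2\sqrt{kn},2\sqrt{kn}]$. So $\cA\ge-C_kn^{-k/2}$, and $F\ge-\lambda$.

Finally, write $G^2$ as a Fourier integral and apply Lemma \ref{osc}(ii). This gives $|\cA(\Gamma^2G^2)|\lesssim t^2u_1^2$. Since $\|v\|^2\asymp Nt$, we get $\langle v,\phi v\rangle=O(\|v\|^2/R_0)$. Thus $\phi v_1$ is nearly orthogonal to $v_1$, and the bound on $F\phi F$ follows from the gap.
\end{proof}

For a function $f$ put $\langle f\rangle:=\langle v_1,|G|f\rangle/\langle v_1,|G|\rangle$. This is a convex combination of the values of $f$ on $\Omega_0$. We choose $s_*:=\langle s_E\rangle$.

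\subsection{Diagonal matrices become scalar in Frobenius norm}

Let $\iota$ embed $\ell^2(\Omega_0)$ as diagonal matrices. By \eqref{upper} and Schur's test, $\cS\approx\iota\,tW\cA W\,\iota^*$. The map $(f_a)\mapsto\sum_aT_aU\iota f_a$ has squared norm $\lesssim2^k/(td)$, because different flip sets give different entries. So Lemma \ref{ladder} applies. Write $U_1U_2=|U|^2\phi_{12}$, where $|U|\asymp1$ and $\phi_{12}$ is $1$, $\phi$ or $\bar\phi$. Solving for $\iota^*\cG\iota$ by Lemma \ref{gap} and using Lemma \ref{transfer}, we obtain w.o.p.
\begin{equation}\label{teq}
\iota^*\cG\iota\approx|U|\phi_{12}(1-F\phi_{12})^{-1}|U| .
\end{equation}
Hence $\Tr(f\Im G'f^*\Im G')\lesssim\|Wf\|_F^2$, simultaneously for all $f$ supported on $\Omega_0$ with $\langle f\rangle=0$.

Split $W'=W'_\le+W'_>$ according to whether $|H'-E|\le y$. Then $W'_\le\lesssim L_0^{1/4}\Im G'$. Apply \eqref{diag} at $E+it'$ and at $E+iy$, with the identity $|G'|^2=\Im G'/\Im\zeta$. For every $f$ on $\Omega_0$ this gives
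$$\|fW'\|_F^2\lesssim L_0\|Wf\|_F^2,\qquad\|fW_>'\|_F^2\lesssim\varrho\|Wf\|_F^2 .$$
By Cauchy--Schwarz, $\|W'^{1/2}fW'^{1/2}\|_F^2\lesssim L_0\|Wf\|_F^2$ in general. When $\langle f\rangle=0$, the factor $L_0$ improves to $L_0^{7/8}$.

Write $f=\langle f\rangle1_{\Omega_0}+f_0$. By Lemma \ref{gap}, $|\langle f\rangle|\,\|W\|_F\lesssim\|Wf\|_F$. By \eqref{upper}, replacing $1_{\Omega_0}$ by $1$ causes a negligible error. So $\cJ^*\iota$ has norm $\lesssim L_0^{1/2}$, and is within $O(L_0^{7/16})$ of a map with range $\C W'$. It follows that
$$\cS'=L_0^{-1}\cJ^*\cS\cJ=\nu\omega'\omega'^*+O(L_0^{-1/16})$$
for a real $\nu$. This is (G3), with $\Phi=0$.

\subsection{Diagonal matrices become scalar in operator norm}

\begin{lemma}\label{eth}
Let $f$ be a function on $\Omega$, independent of $g$, with $|f|\lesssim1$. Then, w.o.p.,
$$t'\|W'^{1/2}(f-\langle f\rangle)W'^{1/2}\|\lesssim L_0^{-1/8}.$$
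\end{lemma}

\begin{proof}
We may assume $\langle f\rangle=0$. The blocks involving $W_>'$ are $\lesssim(t'/y)^{1/2}=L_0^{-1/8}$. Put $\mathsf M:=\Gamma^{1/2}(\Im G')\Gamma^{1/2}$ and $f_1:=tf/\Gamma$. We always have $0\le\mathsf M\lesssim\varrho$. The remaining block is $\lesssim\varrho^{-2}\|\mathsf Mf_1\mathsf M\|$. By Lemmas \ref{transfer} and \ref{expand}(ii), it suffices to prove $\|\mathsf Mf_1\mathsf M\|_D\lesssim\varrho^{3/2}$.

Let $r$ be a large absolute power of $n$, and put
$$Y_+:=(\Gamma W)^{1/2}V^r,\qquad Y_-:=(\Gamma W)^{1/2}(\tilde V^*)^r.$$
For a function $p$ with $|p|\lesssim t$, \eqref{ccr} gives $V^*(pW)V\approx tW\cA(p|G|^2)$. If one factor $V$ is replaced by $\tilde V^*$, then $|G|^2$ becomes $G^2$ or $\bar G^2$. Restricting $p$ to $\Omega_0$ changes $pW$ by $O(1/R_0)$. The restricted iterates stay $\lesssim t$, because $Fv\le v$. Hence, for signs $\sigma,\sigma'$,
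$$Y_\sigma^*(p/\Gamma)Y_{\sigma'}\approx W|G|^{-1}(F\phi_{\sigma\sigma'})^r(|G|p),$$
where the right side is a function on $\Omega_0$ extended by zero. Here $\phi_{\sigma\sigma}=1$, and $\phi_{\sigma\sigma'}$ is $\phi$ or $\bar\phi$ otherwise. By Lemma \ref{gap},
$$Y_\sigma^*f_1Y_{\sigma'}\approx0,\qquad Y_+^*Y_-\approx0,\qquad Y_+^*Y_+\approx Y_-^*Y_-\approx\Gamma_r,$$
for a diagonal matrix $\Gamma_r\ge0$.

Put $Q:=\sum_\sigma Y_\sigma(\Gamma_r+L_0^{-10})^{-1}Y_\sigma^*$ and $Z:=1-Q$. Then $\|Q\|_D\lesssim1$, $Qf_1Q\approx0$ and $\|ZY_\pm\|_D\lesssim L_0^{-5}$. So only the first $r$ terms matter in $Z(\Gamma W)^{1/2}R$ and in $Z(\Gamma W)^{1/2}\tilde R^*$, and both operators are $O(1)$. Since $U'\approx RU\tilde R$, we get $\|Z\mathsf MZ\|_D\lesssim1$. By positivity, $\|\mathsf MZ\|_D\lesssim\sqrt\varrho$. The identity $f_1=Qf_1Q+Zf_1+Qf_1Z$ now gives the claim.
\end{proof}

\subsection{Conclusion of the argument}

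For $\zeta\in\cD'$, write $S(G')=\cA G+S(G'-G)$. Apply Lemma \ref{eth} to $f=\cA G$. The matrix $t'W'^{1/2}(f-\langle f\rangle)W'^{1/2}$ has norm $\lesssim L_0^{-1/8}$ and trace norm $\lesssim M'$. So its Frobenius norm is $\lesssim L_0^{-1/16}\sqrt{M'}$.

The term $S(G'-G)$ is negligible in the weighted operator norm, by \eqref{hyp} and \eqref{crude}. It is negligible in $\nn\cdot'$ by \eqref{diag}, treating its diagonal and off-diagonal parts separately. This proves (G4).

It also shows, with \eqref{dyson}, that $s'(\zeta)=\langle s_\zeta\rangle+O(L_0^{-1/8})$. The upper, lower and Lipschitz bounds for $s_\zeta$ pass to this average and give (G1). This completes the proof of Proposition \ref{first}, and hence of Theorem \ref{main}. \qed

\end{document}
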